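\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,theorem}
\theoremheaderfont{\normalfont\bfseries}
\theoremstyle{change}
\theorembodyfont{\normalfont\itshape}
\newtheorem{lemma}{Lemma.}[subsection]
\newtheorem{thm}[lemma]{Theorem.}
\newtheorem{prop}[lemma]{Proposition.}
\newtheorem{cor}[lemma]{Corollary.}
\theorembodyfont{\normalfont}
\newtheorem{example}[lemma]{Example.}
\newtheorem{numbered}[lemma]{$\!\!$}
\newenvironment{para}[1]{\begin{numbered}\textbf{#1}}{\end{numbered}}
\newenvironment{pf}{\par\noindent\emph{Proof.} }{\hfill$\Box$\par\medskip}
\newcommand{\topic}[1]{\par\medskip\noindent\textbf{#1} }
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\NN}{\mathcal{N}}
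\newcommand{\XX}{\mathcal{X}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\zz}{\mathfrak{z}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\ov}{\overline}
\newcommand{\half}{\tfrac12}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Fr}{\operatorname{Fr}}

\title{Boundary cycles and central derivatives\\ of unitary $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
To an automorphic representation of a definite unitary group over $\Q$,
algebraic cycles are attached in the boundary of a Kuga variety over a ball
quotient. If the $L$-function vanishes at the centre, the cycles are
homologically trivial, and their height is shown to be a multiple of the central
derivative. A simple zero therefore yields a nonzero class in the Chow group, as
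the Beilinson--Bloch conjecture predicts. The rank of the group is any multiple
of four, and the weights are only required to avoid $\pm\half$. Ramification of
arbitrary depth is allowed at the split primes, apart from certain Steinberg
factors.
\end{abstract}

\section*{Introduction}

\topic{Central derivatives and algebraic cycles.}
By the conjecture of Beilinson~\cite{Bei} and Bloch~\cite{Bl}, a central zero of
the $L$-function of a motive of odd weight is explained by a homologically
trivial cycle of infinite order. For a simple zero, the derivative should be the
height of that cycle. For modular forms such a formula is due to
Gross--Zagier~\cite{GZ} and S.~Zhang~\cite{Zh}. In higher rank,
Li--Liu~\cite{LL} proved the nonvanishing of the Chow group, under local
hypotheses, for representations of smallest weight of even unitary groups over
totally real fields other than $\Q$. Y.~Liu~\cite{Liu} has recently studied
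higher weights. These works use generating functions of special cycles. For
unitary groups over $\Q$, nonzero Selmer classes were obtained from $p$-adic
families by Skinner--Urban~\cite{SU} and Bella\"iche--Chenevier~\cite{BeCh}, but
that method produces no cycles.

\topic{Eisenstein cohomology.}
A different source was proposed by G.~Harder~\cite{Ha}. A central zero removes a
pole of an Eisenstein series. The resulting cohomology class defines an extension
of motives, and the second term of the constant term, which involves the
derivative, should measure its height. This idea of Harder underlies
Section~\ref{Sec:arch}. It was pursued for Picard surfaces by
Bajpai--Cavicchi~\cite{BaCa}. For the cusp form of weight $18$,
Canning--Kong--Pandharipande--Petersen--Pixton--Schmitt~\cite{CKP} have
identified Harder's extension with the Abel--Jacobi class of a cycle in the
boundary of $\ov{\mathcal M}_{2,14}$.

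\topic{Boundary cycles on ball quotients.}
Let $K$ be an imaginary quadratic field of odd discriminant. Let $V_0$ be a
positive definite hermitian space over $K$ of even dimension $m$, split at all
finite places. Such a space exists exactly when $4$ divides $m$. Let $\sigma$ be
an automorphic representation of $\mathrm U(V_0)$ whose infinite component has
highest weight
$$
\mu_1\geq\dots\geq\mu_a>0>\mu_{a+1}\geq\dots\geq\mu_m ,
$$
and put $b=m-a$. Let $\chi$ be an unramified Hecke character of $K$, trivial on
$\A_\Q^\times$, with $\chi_\infty(\lambda)=(\lambda/|\lambda|)^{b-a}$. (One
always exists if $K\neq\Q(\sqrt{-3})$.) Write $\Pi$ for the base change of
$\sigma$ twisted by $\chi^{-1}$. Only its components at split and unramified
places are needed, and these are defined locally. The weights $\mu_i+a-i+\half$
of $\Pi$ can be any distinct elements of $\half+\mathbb Z$ other than
$\pm\half$. Three conditions are imposed throughout.
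\begin{enumerate}
\item[(i)] Every $\sigma_p$ is tempered.
\item[(ii)] If $p$ is not split in $K$, then $\sigma_p$ is spherical
(cf.~\ref{setup}).
\item[(iii)] At a split place $v$, write $\Pi_v$ as a product of discrete series.
No factor is the twist of a Steinberg representation $\St_\nu$, $\nu\geq2$, by
an unramified character of finite order.
\end{enumerate}
In Section~\ref{Sec:cycles}, a cycle $Z(\varphi)$ on a smooth projective Kuga
variety for $\mathrm U(m+1,1)$ is attached to each vector $\varphi$ of a
representation induced from $\sigma$. The main result (Theorem~\ref{main} and
Corollary~\ref{nonzero}) is the following.

\medskip\noindent
{\itshape If $L(\half,\Pi)=0$, the cycles $Z(\varphi)$ are homologically
trivial. For vectors with separated supports, their height is
$$
\langle Z(\varphi),Z(\varphi')\rangle
= C\cdot\frac{(L^S)'(\half,\Pi)}{L^S(\frac32,\Pi)}\cdot(M_S\varphi,\varphi'),
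$$
where $C\neq0$ and $M_S$ is a product of local intertwining operators. If the
zero is simple, some $Z(\varphi)$ is nonzero in the Chow group.}

\medskip
No upper bound for the Chow group is claimed, nor the nonvanishing of an
Abel--Jacobi class.

\topic{Local heights.}
At the infinite places, the Green form of $Z(\varphi)$ is an explicit Eisenstein
series. This alone does not show that the cycle is nonzero, since the archimedean
height could be cancelled by logarithms of bad primes. In
Section~\ref{Sec:finite} all finite local heights are shown to vanish. At a
ramified split prime, the obstruction is a quotient of a standard module, so if
nonzero it has the Langlands quotient as a constituent. On the other hand it
comes from vanishing cycles, and Boyer's description of the Lubin--Tate
tower~\cite{Boy} excludes that constituent.

\section{Boundary cycles and their heights}\label{Sec:cycles}

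\subsection{Preliminaries}

\begin{para}{Set-up.}\label{setup}
Fix $K\subset\C$. Cycles and Chow groups have complex coefficients. Let
$V=Ke_+\oplus V_0\oplus Ke_-$ be the sum of $V_0$ and a hyperbolic plane, let
$G=\mathrm U(V)$, and let $P=MN$ be the stabilizer of the isotropic line $Ke_+$.
An element $(\lambda,\gamma)$ of $M=K^\times\times\mathrm U(V_0)$ acts on the
three summands by $\lambda$, $\gamma$ and $\ov\lambda{}^{-1}$.

Choose a lattice $\Lambda\subset V$, compatible with the decomposition, which is
self-dual at the unramified primes and has dual $\varpi^{-1}\Lambda$ at each
ramified prime $\varpi$ of $K$. Its stabilizer $U_p^0\subset G(\Q_p)$ is a special
maximal compact subgroup. The word \emph{spherical} refers to $U^0_p$, or to its
intersection with $\mathrm U(V_0)$. A \emph{level} is an open subgroup
$U=\prod U_p$, where $U_p=U_p^0$ for non-split $p$ and $U_p$ is a principal
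congruence subgroup for split $p$. At two split primes at least, $U_p$ is required
to have level $\geq3$.
\end{para}

\begin{para}{The Kuga variety.}\label{kuga}
Let $E$ be an elliptic curve on which $\OO_K$ acts, through $K\subset\C$ on the
Lie algebra, and identify $H_1(E,\Q)$ with $K$. Let $X$ be the moduli space of
polarized abelian varieties $A$ with an $\OO_K$-action of signature $(m+1,1)$ and
a $U$-orbit of isometries
$\Lambda\otimes\hat{\mathbb Z}\to\Hom_{\OO_K}(\hat TE,\hat TA)$,
cf.~\cite{RSZ1}. Then
$$
X(\C)=G(\Q)\backslash\DD\times G(\A_f)/U,
$$
where $\DD$ is the ball of negative lines in $V_\R$. Put
$$
W=A^n\times E^{n'},\qquad n=\max|\mu_i|-1,\qquad n'=|\mu_1+\dots+\mu_m|,
$$
the power of $A$ being taken over $X$.

The toroidal compactification $\ov X$ is canonical. Its boundary $D$ is a disjoint
union of abelian varieties $D_c$, indexed by the cusps
$c\in P(\Q)\backslash G(\A_f)/U$. Let $\ov W\to\ov X$ be a smooth projective
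toroidal compactification of $W$ with simple normal crossings
(Pink~\cite{Pi}, Lan~\cite{Lan1}), and write $W_c=\sum m_iW_i$ for the pull-back
of $D_c$.

Along $D_c$ the universal abelian variety degenerates to an extension of a
constant abelian variety $B$ by a torus. Near $W_c$, the variety $\ov W$ is the
quotient, by a lattice of translations, of an open subset of a toric bundle over
an abelian variety $B_c$. This $B_c$ is isogenous to
$D_c\times B^n\times E^{n'}$, hence to a power of $E$. The components of all
intersections of the $W_i$ are smooth projective toric bundles over $B_c$.
\end{para}

\begin{para}{Coordinates.}\label{coord}
Identify $V_{0,\R}$ with $\C^m$ orthonormally. After a rescaling of $e_+$ in
$V_\R$, the points of $\DD$ are spanned by the vectors $ue_++z+e_-$ with
$$
r:=2\operatorname{Im}u-|z|^2>0.
$$
The universal cover of a component of $W$ is
$\widetilde W=\DD\times V_\R^n\times\C^{n'}$, and $G(\R)\ltimes V_\R^n$ acts on it
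holomorphically. For $x=x_+e_++x_0+x_-e_-$ in $V_\R$, the function
$w=x_0-x_-z\in\C^m$ is holomorphic. Denote its $n$ copies by
$w^{(1)},\dots,w^{(n)}$, put $w^{(0)}=z$, and let $y$ be the coordinate on
$\C^{n'}$. Together these are linear coordinates on $B_c$.

The group $N(\R)$ translates $z$ and fixes $r$ and $w$. The element
$(\lambda,\gamma)$ acts by
$$
(r,z,w)\mapsto(|\lambda|^2r,\ \ov\lambda\gamma z,\ \gamma w).
$$
Translation by $\xi\in V_\R$ sends $w$ to $w+\xi_0-\xi_-z$. A local equation of
$D_c$ is $\exp(2\pi iu/t_c)$, where $t_c>0$ is the width of the cusp.
\end{para}

\subsection{Primitive forms and boundary cycles}

\begin{para}{The forms.}
Put
$$
h_0=\bigwedge_{i\leq a}\ \bigwedge_{\alpha=0}^{\mu_i-1}dw_i^{(\alpha)}
\ \wedge\ \bigwedge_{i>a}\ \bigwedge_{\alpha=0}^{|\mu_i|-1}d\ov w_i^{(\alpha)}
\ \wedge\ \eta ,
$$
where $\eta$ is the product of all $d\ov y_j$ if $\sum\mu_i\geq0$, and of all
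$dy_j$ otherwise. This form has type $(k,k)$, with $2k=\sum|\mu_i|+n'$. Its degree
along the base is $m$, and its degree along the fibres is $d=2k-m$. Its translates
under $\mathrm U(m)$ span an irreducible representation $\PP$, dual to
$\sigma_\infty$.
\end{para}

\begin{lemma}\label{primitive}
Every $h\in\PP$ is closed, and is invariant under $N(\R)$ and under translations.
Furthermore $\lambda^*h=\ov\lambda{}^a\lambda^bh$, and $dd^cr\wedge h=0$.
\end{lemma}

\begin{pf}
It suffices to treat $h_0$. A translation changes $dw_i$ by a multiple of $dz_i$.
Whenever $dw_i$ occurs in $h_0$ so does $dz_i$, and likewise for the conjugates.
This gives the invariance under translations. The action of $N(\R)$ and of
$\lambda$ is read off from \ref{coord}. Finally $dd^cr$ is a multiple of
$\sum dz_i\wedge d\ov z_i$, and for each $i$ one of $dz_i$, $d\ov z_i$ divides
$h_0$.
\end{pf}

In particular $h$ extends to a smooth closed form near $W_c$. With
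$d^c=(\partial-\ov\partial)/4\pi i$, the Poincar\'e--Lelong formula gives the
equation of currents
\begin{equation}\label{PL}
dd^c[2\pi rh]=-t_c\,\delta_{W_c}\wedge h .
\end{equation}

\begin{para}{The induced representation.}
Consider the smooth functions $\varphi:N(\A_f)\backslash G(\A_f)\to\PP$ such that
the form $r\varphi(g)$ on $\widetilde W\times G(\A_f)$ is $P(\Q)$-invariant. The
modulus character of $P$ is $|\lambda|_K^{m+1}$, and $\lambda$ multiplies $rh$ by
$|\lambda|^{m+2}\chi_\infty(\lambda)$. Hence $\chi\otimes\sigma$ defines a direct
summand
$$
I=\textstyle\bigotimes_pI_p,\qquad
I_p=\operatorname{Ind}_{P(\Q_p)}^{G(\Q_p)}
\big(\chi_p|\cdot|_K^{1/2}\otimes\sigma_p\big)
$$
of this space of functions, the induction being normalized. By (i), each $I_p$ is
a standard module. Its unique irreducible quotient $J_p$ is the image of the
standard intertwining operator $M_p$, which converges absolutely.
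\end{para}

\begin{para}{Boundary cycles.}\label{cycles}
Let $\varphi\in I^U$. For a cusp $c$, represented by $g$, put $h_c=\varphi(g)$. On
a power of $E$, every class of type $(k,k)$ is a complex linear combination of
products of divisors. So there are cycles $Z_i$ on the components $W_i$ of $W_c$
with cohomology class $t_cm_i\,h_c|_{W_i}$. Choose them in any way, and put
$$
Z(\varphi)=\sum_c\sum_iZ_i .
$$
This is a cycle of codimension $k+1$ on $\ov W$. All results below hold for every
choice of the $Z_i$.
\end{para}

\begin{para}{The class on the base.}\label{base}
Let $\VV$ be the local system on $X$ formed by the $d$'th cohomology of the fibres
of $W$. Using multiplication by integers, $H^{m+1}(X,\VV)$ is a canonical summand
of $H^{2k+1}(W)$. Let $\FF=j_*\VV$, where $j:X\to\ov X$. Then
$$
H^{m+2}_D(\ov X,\FF)=H^m(D,\VV_{\rm co})(-1),
$$
where $\VV_{\rm co}$ denotes the coinvariants of the local monodromy. The constant
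sheaf $H^d(B^n\times E^{n'})$ maps to $\VV_{\rm co}$, so the classes $t_c[h_c]$
define an element
$$
\zz(\varphi)\in H^{m+2}_D(\ov X,\FF).
$$
By Lemma~\ref{primitive}, the form $\theta=-2\pi\,d^cr\wedge h_c$ on a punctured
neighbourhood of $D$ is closed. By~(\ref{PL}), its boundary on $\ov X$ is
$\zz(\varphi)$, and its boundary on $\ov W$ is the class of $Z(\varphi)$. The map
$\varphi\mapsto\zz(\varphi)$ commutes with change of level and with $G(\A_f)$.
\end{para}

\begin{lemma}\label{residue}
If a class in $H^{m+1}(X,\VV)$ has boundary $\zz(\varphi)$, then its boundary in
$H^{2k+2}_{\ov W\setminus W}(\ov W)$ is the class of $Z(\varphi)$.
\end{lemma}

\begin{pf}
Near $D$ the class differs from $\theta$ by an element of $H^{m+1}(D,\FF)$. This
group has weights $\leq2k+1$, while $H^{2k+2}_{\ov W\setminus W}(\ov W)$ has
weights $\geq 2k+2$.
\end{pf}

\begin{lemma}\label{galois}
Let $\tau$ be an automorphism of $\C$ over $K$, acting on varieties and cycles but
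not on coefficients. It carries the classes $t_c[h_c]$ attached to $(E,\varphi)$
to $\varepsilon_\tau$ times those attached to $(E^\tau,\varphi)$, where
$\varepsilon_\tau\neq0$ is independent of $\varphi$. If $\tau$ fixes a field of
definition of $E$, then $\varepsilon_\tau=1$.
\end{lemma}

\begin{pf}
At a cusp, let $T$ and $B$ be the toric and abelian parts of the degeneration. The
module $\Hom(\hat TE,\hat TA)_\Q$ has a filtration with graded pieces
$$
\Hom\big(\hat TE,\,X_*(T)\otimes\A_f(1)\big),\qquad \Hom(E,B)\otimes\A_f,
$$
and the dual of the first. A representative $g$ of the cusp is found by choosing a
basis of the $K$-line $X_*(T)_\Q$ and an isometry $\Hom(E,B)_\Q\cong V_0$, and
expressing the level structure in these terms.

Conjugation by $\tau$ transports both choices. It therefore preserves the
filtration and the middle piece. It changes the first piece by the idele $\lambda$
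determined by $\tau:\hat TE(-1)\to\hat TE^\tau(-1)$. So the cusp of $g$ goes to
the cusp of $\lambda g$, with $\lambda$ independent of $g$.

The same choices identify $\Hom(E,B_c)_\Q$ with $V_0^{n+1}\oplus K^{n'}$. Divisor
classes on $B_c$ are hermitian forms on this space, and $\tau$ respects that
description. Hence $\tau$ sends the class of $h\in\PP$ to a constant multiple of
the class of $h$. Finally, passing from $g$ to $\lambda g$ multiplies $\varphi(g)$
and the width by constants. If $\tau$ fixes a field of definition of $E$, then
$\lambda$ is a unit idele. All the constants are then $1$, because $\chi$ is
unramified.
\end{pf}

\subsection{Heights and main result}

\begin{para}{The height pairing.}\label{height}
(See Beilinson~\cite{Bei} and Scholl~\cite{Sch}.) Let $F\supset K$ be a number
field over which $\ov W$ and the cycles are defined. Let $Z$ and $Z'$ be
homologically trivial cycles with disjoint supports, of codimension $k+1$ and of
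dimension $k$ respectively. Their local index at an infinite place is
$\int_{Z'}g_Z$, where $g_Z$ is a Green form with $dd^c[g_Z]+\delta_Z=0$.

At a finite place $\pp$, use geometric $\ell$-adic cohomology with
$\pp\nmid\ell$, and let $\NN$ be the logarithm of the unipotent part of inertia.
Call $Z$ \emph{unramified} at $\pp$ if it is the boundary of a class in
$H^{2k+1}(\ov W\setminus|Z|)$ killed by $\NN$, and similarly for $Z'$. If both are
unramified, lift such a class to $x\in H^{2k+1}(\ov W\setminus|Z|,|Z'|)$. Then
$\NN x$ comes from $H^{2k}(|Z'|)$, and its value on $Z'$ is the local index.
(Complex coefficients are transported by an isomorphism $\C\cong\ov\Q_\ell$. The
arguments below hold for every such isomorphism, so they also apply to complex
conjugate cycles.)

The height is the sum of the local indices with the usual weights. By the product
formula it is zero if $Z$ is rationally trivial.
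\end{para}

\begin{para}{Notation.}
Let $\mathcal L$ be a divisor class on $\ov W$ which restricts on $W$ to the
symmetric rigidified class of the polarization. Put $e=\dim W-2k-1$, and let
$\langle Z(\varphi),Z(\varphi')\rangle$ be the height of $Z(\varphi)$ and
$\mathcal L^e\cdot\ov{Z(\varphi')}$. Two vectors $\varphi,\varphi'\in I^U$ are
\emph{separated} if there are two split primes $q$, at which $U$ has level
$\geq3$, such that for each of them the supports of $\varphi$ and $\varphi'$ have
disjoint images in $P(\Q_q)\backslash G(\Q_q)$.

Let $S$ be a finite set of primes which contains those ramified in $K$ and those
with $U_p\neq U_p^0$. A superscript $S$ removes the Euler factors at $S$ and at
infinity. By (i), the order of $L^S(s,\Pi)$ at $s=\half$ does not depend on $S$.
Let $M_S$ be the product of the $M_p$ for $p\in S$, extended by sending normalized
spherical vectors to normalized spherical vectors. It takes values in the
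representation induced from $\chi|\cdot|_K^{-1/2}\otimes\sigma$. The invariant
sesquilinear pairing of that representation with $I$ is written $(\ ,\ )$.
\end{para}

\begin{thm}\label{main}\textsc{Height formula.}
Suppose $L^S(\half,\Pi)=0$. For $\varphi\in I^U$, the cycle $Z(\varphi)$ is
homologically trivial and unramified at all finite places. If $\varphi$ and
$\varphi'$ are separated, then
$$
\langle Z(\varphi),Z(\varphi')\rangle
=C\cdot\frac{(L^S)'(\half,\Pi)}{L^S(\frac32,\Pi)}\cdot(M_S\varphi,\varphi'),
$$
where $C\neq0$ does not depend on $\varphi$ and $\varphi'$.
\end{thm}

The local indices are computed in the next two sections, and the proof is
assembled in Section~\ref{Sec:end}. From now on $L^S(\half,\Pi)=0$ is assumed.

\section{Eisenstein series and the infinite places}\label{Sec:arch}

\subsection{The constant term}

\begin{para}{The Eisenstein series.}
Extend $\varphi$ to the flat section $\varphi_s$, with $\varphi_1=\varphi$, for
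which $r^s\varphi_s$ is $P(\Q)$-invariant. Put
$$
\GG_s=\sum_{\gamma\in P(\Q)\backslash G(\Q)}\gamma^*(r^s\varphi_s).
$$
Translation invariant forms on $\widetilde W$ are the sections of a homogeneous
vector bundle on $\DD$. So $\GG_s$ is a vector-valued Eisenstein series for
$\chi|\cdot|_K^{s-1/2}\otimes\sigma$, and at the same time a $(k,k)$-form on $W$.

The group $G$ has $\Q$-rank one. Such series therefore continue meromorphically,
are holomorphic wherever their constant term along $P$ is, and differ from that
constant term by a form which decreases rapidly in $r$ together with its
derivatives (see \cite{MW}, I.2 and IV.1).
\end{para}

\begin{lemma}\label{constant}
The constant term of $\GG_s$ is
$$
r^s\varphi_s+r^{1-s}\,c(s)\,
\frac{L^S(s-\half,\Pi)\,\zeta^S(2s-1)}{L^S(s+\half,\Pi)\,\zeta^S(2s)}\,
M_S(s)\varphi_s ,
$$
where $c(s)$ is a scalar function, holomorphic and nonzero at $s=1$.
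\end{lemma}

\begin{pf}
The finite part is Langlands' formula~\cite{Lang}. The second $L$-function in it
is $\zeta$ because $m$ is even and $\chi$ is trivial on $\A_\Q^\times$.

At infinity the maximal compact subgroup is $\mathrm U(m+1)\times\mathrm U(1)$.
Order the coordinates of $\C^{m+1}$ by inserting the extra one between the
positions $a$ and $a+1$. At the base point of $\DD$, the form $h_0$ is then a
product of extremal vectors for a single Borel subgroup. So the section $r^sh$
involves only the type
$$
\kappa=(\mu_1,\dots,\mu_a,0,\mu_{a+1},\dots,\mu_m;\ b-a).
$$
The types of the induced representation are those whose first $m+1$ entries
interlace $\mu$ and whose entries have the same sum as those of $\kappa$. Each has
multiplicity one. Thus the intertwining integral sends $r^sh$ to $c(s)r^{1-s}h$
for a scalar $c(s)$. The integral converges at $s=1$, and its image there is the
Langlands quotient.

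By Vogan's theorem~\cite{Vo}, the Langlands quotient contains every minimal type.
It remains to see that $\kappa$ is minimal. Put
$x=\kappa+(m,m-2,\dots,-m;0)$. Then $x_{a+1}=x_{m+2}=b-a$. Moreover $x_i>b-a$ for
$i\leq a$, and $x_i<b-a$ for $a+2\leq i\leq m+1$. Any other type is
$\kappa+\delta$, where $\sum\delta_i=0$, and where $\delta_i\geq0$ and
$\delta_i\leq0$ in these two ranges respectively. Hence
$$
|x+\delta|^2-|x|^2=|\delta|^2+2\sum_i(x_i-b+a)\,\delta_i>0,
$$
as required.
\end{pf}

At $s=1$ the zero of $L^S(s-\half,\Pi)$ cancels the pole of $\zeta^S(2s-1)$, and
the denominator is an absolutely convergent Euler product. So $\GG_s$ is
holomorphic there. The constant term of $\GG:=\GG_1$ is
\begin{equation}\label{flat}
r\varphi+\varphi^\flat,\qquad
\varphi^\flat=c(1)\,\frac{\operatorname{Res}_{s=1}\zeta^S(s)}{2\,\zeta^S(2)}
\cdot\frac{(L^S)'(\half,\Pi)}{L^S(\frac32,\Pi)}\,M_S\varphi .
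\end{equation}

\begin{prop}\label{green}
The form $\GG$ is integrable on $\ov W$, and
$$
dd^c[2\pi\GG]=-\sum_ct_c\,\delta_{W_c}\wedge h_c .
$$
The cycle $Z(\varphi)$ is homologically trivial, and $\zz(\varphi)$ maps to zero
in $H^{m+2}(\ov X,\FF)$.
\end{prop}

\begin{pf}
By Lemma~\ref{primitive},
$$
dd^c(r^sh)=s(s-1)\,r^{s-2}\,dr\wedge d^cr\wedge h .
$$
So $dd^c\GG_s$ is $s(s-1)$ times another Eisenstein series for the same induced
representation. Its constant term involves the same ratio of $L$-functions and
convergent local integrals, so it too is holomorphic at $s=1$. Hence $dd^c\GG=0$
on $W$.

Near $W_c$, write $\GG=rh_c+h_c^\flat+R$ according to~(\ref{flat}). The form
$h_c^\flat$ is smooth and closed. In toroidal coordinates $q_i$, the function $r$
is comparable to $-\sum\log|q_i|$. The invariant frames are expressed in the
logarithmic frame of $\ov W$ with coefficients bounded by a power of $r$. So in
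the logarithmic frame, the coefficients of $R$ and its derivatives decrease faster
than any power of $r$. Such forms are integrable and give no boundary term in
Stokes' formula. The equation of currents now follows from~(\ref{PL}), and it
shows that $Z(\varphi)$ is homologically trivial.

Finally, $d^c\GG$ is a closed form with values in $\VV$. Near $D$ it is
cohomologous to its average over $N$, which is $d^cr\wedge h_c$. So
$\zz(\varphi)$ is the boundary of the global class $[-2\pi\,d^c\GG]$.
\end{pf}

\subsection{The local index}

\begin{prop}\label{arch}
If $\varphi$ and $\varphi'$ are supported on disjoint sets of cusps, the local
index of $Z(\varphi)$ and $\mathcal L^e\cdot\ov{Z(\varphi')}$ at the place
$F\subset\C$ is $C_E\,(\varphi^\flat,\varphi')$. Here $C_E\neq0$, and the argument
of $C_E$ is independent of $E$.
\end{prop}

\begin{pf}
Write $Z$ and $Z'$ for the two cycles. At each cusp in the support of $\varphi'$,
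take a smooth function $\psi(r)$ which vanishes for $r\leq r_0$ and equals $r$ for
$r\geq r_0+1$, with $r_0$ large. Put
$$
\beta=2\pi\sum_c\psi''(r)\,dr\wedge d^cr\wedge\ov{h'_c}.
$$
This is a closed form with compact support in $W$. Let $\omega_1$ be a smooth
Chern form of $\mathcal L$.

Apply~(\ref{PL}) to $\psi(r)\ov{h_c'}$, and the $dd^c$-lemma on the $W_i$. This
shows that $\delta_{Z'}-\beta\wedge\omega_1^e$ is $dd^c$ of a current supported
near the cusps of $\varphi'$. There $g_Z$ is smooth and $dd^c$-closed, so the index
is $\int g_Z\wedge\beta\wedge\omega_1^e$.

By Proposition~\ref{green} and the $dd^c$-lemma on the $W_i$, the current
$g_Z-2\pi\GG$ is the sum of a $dd^c$-closed current and a current supported on the
boundary. The form $\beta\wedge\omega_1^e$ is exact, hence $dd^c$-exact, and it
vanishes near the boundary. So the index is
$2\pi\int\GG\wedge\beta\wedge\omega_1^e$.

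On $W$, the form $\omega_1$ differs from the invariant form $\omega$ of the
polarization by $dd^c$ of a function. Since $\GG\wedge\beta$ is $dd^c$-closed with
compact support, $\omega_1$ may be replaced by $\omega$. Now
$\beta\wedge\omega^e$ is $N(\R)$-invariant, so $\GG$ may be replaced by its
constant term. At these cusps the constant term is $h_c^\flat$.

The top degree form $h\wedge\ov{h'}\wedge dr\wedge d^cr\wedge\omega^e$ defines a
$\mathrm U(m)$-invariant pairing on $\PP$. It is nonzero for $h=h'=h_0$, since
$\omega$ is positive along the fibres. It is therefore a nonzero multiple of the
inner product of $\PP$. As $\int\psi''\,dr=1$, the index is a nonzero constant
times
$$
\sum_c t_c\operatorname{vol}(D_c)\,(h_c^\flat,h_c')_\PP .
$$
Here $t_c\operatorname{vol}(D_c)$ is the covolume in $N(\R)$ of the stabilizer of
the cusp, so the sum is a positive multiple of $(\varphi^\flat,\varphi')$. The
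curve $E$ enters only through positive volume factors.
\end{pf}

\section{Vanishing cycles and the finite places}\label{Sec:finite}

Fix a finite place $\pp$ of $\ov\Q$, lying over $p$, and a prime $\ell\neq p$.

\subsection{Integral models}

\begin{para}{The models.}\label{models}
The curve $E$ has a model with good reduction over a finite unramified extension
$L$ of $K_\pp$. The moduli problem of \ref{kuga} then has an integral model $\XX$
over $\OO_L$, see Rapoport--Smithling--Zhang~\cite{RSZ1,RSZ2}. It is smooth when
$U_p=U_p^0$. For $p$ ramified in $K$ this is the smoothness of the
$\varpi$-modular case, which requires $p$ odd and $\dim V$ even.

For $p$ split, let $v$ be the prime of $K$ over $p$ for which $A[v^\infty]$ has
dimension one, and identify $G(\Q_p)$ with $\GL(V_v)=\GL_{m+2}(\Q_p)$. The group
$E[v^\infty]$ is \'etale. The models are defined by Drinfeld level structures, and
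$G(\Q_p)$ acts on their tower.

The models have proper toroidal compactifications $\ov\XX$, with boundary $\cD$
(Lan~\cite{Lan2}, Lan--Stroh~\cite{LS}). No cone decomposition has to be chosen,
and the maps of the tower extend. \'Etale locally along the boundary, the pair
$(\ov\XX,\cD)$ is a product $(\A^1\times\cD,\,0\times\cD)$. On strict
henselizations, $\VV$ is pulled back from a unipotent local system on
$\A^1\setminus0$.

From now on the models are taken over the strict henselization of $\OO_L$, and
$\FF=j_*\VV$ is formed on $\ov\XX$. The special fibre is denoted $Y$, and
geometric Frobenius is denoted $\Fr$.
\end{para}

\begin{para}{Nearby cycles.}\label{nearby}
Let $\Psi$ be the direct summand of the nearby cycles of the constant sheaf on
which inertia acts unipotently. In the smooth case $\Psi$ is the constant sheaf.

For $p$ split, stratify $Y$ by the height $\nu$ of the connected part of
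$A[v^\infty]$. The boundary lies in the stratum $\nu=1$, since there
$A[v^\infty]$ contains a multiplicative group coming from the torus. Let $Y_\nu$
be the part of the stratum where the kernel of the Drinfeld structure is the
standard summand of rank $\nu$. The following facts concern the tower at $p$. They
depend only on the deformation theory of $A[v^\infty]$.
\begin{enumerate}
\item[(a)] (Harris--Taylor~\cite{HT}, III.4 and IV.2.) The compactly supported
cohomology of the stratum, with coefficients in $R^i\Psi\otimes\FF$, is
parabolically induced from that of $Y_\nu$, which is a representation of
$\GL_\nu\times\GL_{m+2-\nu}$. The factor $\GL_\nu$ acts on $Y_\nu$ through the
valuation of the determinant. An element of valuation $-f$ divides $A[v^\infty]$
by its connected subgroup of order $p^f$.
\item[(b)] (Boyer~\cite{Boy}, Th\'eor\`eme 2.3.5, together with \cite{HT}, IV.2.)
The sheaf $R^0\Psi$ is constant of rank one, and $R^i\Psi$ vanishes on $Y_\nu$ for
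$i\geq\nu$. For $0<i<\nu$ it is constant on $Y_\nu$. Its fibre is a constituent
$s_{\nu,i}$, other than the trivial one, of the representation of $\GL_\nu$ on
functions on its flag variety, and Frobenius acts on it by a scalar. Real powers
of $|\det|$ are ignored here, and the scalar is a real power of $p$.
\end{enumerate}
In particular $s_{\nu,i}$ has no spherical vector.
\end{para}

\begin{lemma}\label{extend}
The class $\zz(\varphi)$ extends uniquely to $H^{m+2}_{\cD}(\ov\XX,\FF)$, and
$\Fr$ acts on it by a positive scalar of weight $2k+2$. The kernel of the
specialization map $H^{m+2}(Y,\FF)\to H^{m+2}(\ov X,\FF)$ is a quotient of
$H^{m+1}(Y,\tau_{\geq1}\Psi\otimes\FF)$.
\end{lemma}

\begin{pf}
The product structure in \ref{models} has three consequences. First, the unipotent
nearby cycles of $\FF$ are $\Psi\otimes\FF$. Since $R^0\Psi$ is the constant
sheaf, this gives the last assertion. Second, the unipotent nearby cycles of $\cD$
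are trivial, as they are on the stratum $\nu=1$. Third,
$H^{m+2}_{\cD}(\ov\XX,\FF)=H^m(\cD,\VV_{\rm co})(-1)$, with $\VV_{\rm co}$ lisse.

By proper base change, this group is therefore the part of
$H^m(D,\VV_{\rm co})(-1)$ on which inertia is unipotent. By Lemma~\ref{galois},
the class $\zz(\varphi)$, twisted by $k+1$, is invariant under the Galois group of
$L$.
\end{pf}

\subsection{Vanishing on the special fibre}

\begin{prop}\label{special}
The image of $\zz(\varphi)$ in $H^{m+2}(\ov\XX,\FF)=H^{m+2}(Y,\FF)$ is zero.
\end{prop}

\begin{pf}
By Proposition~\ref{green}, the image lies in the kernel of specialization. If $p$
is not split, the model is smooth and that kernel is zero.

Let $p$ be split. Fix $U^p$ and pass to the limit over $U_p$. By the uniqueness in
Lemma~\ref{extend}, the classes in question form a quotient of the
$G(\Q_p)$-module $I^{U^p}$, which is a finite sum of copies of $I_p$. If this
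quotient is nonzero, it has $J_p$ as a constituent. We show that this is
impossible.

\emph{The Frobenius eigenvalue.} Let the residue field of $L$ have $p^f$ elements,
and let $\pi_E\in\OO_K$ be the Frobenius endomorphism of $E$. It generates
$\ov v^f$. Let $[\pi_E]$ be the operator on $\FF$ induced by the action of $\pi_E$
on $A^n\times E^{n'}$, and put
$$
\Theta=\Fr\circ[\pi_E]^{-1}.
$$
This operator commutes with $G(\Q_p)$. On the forms of $\PP$, the operator
$[\pi_E]$ acts by $\pi_E^{k-a}\ov\pi_E^{k-b}$, which is a positive multiple of
$\chi_\infty(\pi_E)$. Since $\chi$ is unramified and trivial on
$K^\times\A_\Q^\times$, we have $\chi_\infty(\pi_E)=\chi_v(p)^f$. So all the
$\zz(\varphi)$ are eigenvectors of $\Theta$, with one and the same eigenvalue
$$
\vartheta\in\chi_v(p)^{-f}\cdot\R_{>0}.
$$

Now consider the quasi-isogeny $A\to A^{(p^f)}$ given by relative Frobenius
divided by $\pi_E$. It preserves the polarization, the level structure away from
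$p$, and the \'etale part of the Drinfeld structure. On $A[v^\infty]$ it is the
quotient by the connected subgroup of order $p^f$. By \ref{nearby}(a), an element
of $\GL_\nu$ whose determinant has valuation $-f$ therefore acts on
$H_c^*(Y_\nu,\FF)$ as $\Theta$.

Let $\Sigma$ be the set of characters $\chi_v\,\epsilon\,|\cdot|^x$ of
$\Q_p^\times$, with $\epsilon$ unramified of finite order and $x$ real. It follows
from \ref{nearby} that every constituent of the generalized
$\vartheta$-eigenspace of $H^*(Y,\tau_{\geq1}\Psi\otimes\FF)$ is a constituent of
\begin{equation}\label{bad}
\big(s_{\nu,i}\otimes(\xi\circ\det)\big)\times\rho
\end{equation}
for some $0<i<\nu$, some $\xi\in\Sigma$ and some irreducible $\rho$. Here $\times$
denotes parabolic induction. By Lemma~\ref{extend}, it remains to show that $J_p$
does not occur in~(\ref{bad}).

\emph{The Langlands quotient.} The set $\Sigma$ is stable under twisting by
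$|\cdot|$. Hence by Zelevinsky~\cite{Ze}, every irreducible representation $\rho$
of a general linear group is uniquely a product $\rho_\Sigma\times\rho'$ of
irreducible representations, where the cuspidal support of $\rho_\Sigma$ lies in
$\Sigma$ and that of $\rho'$ avoids $\Sigma$. Conversely, all such products are
irreducible.

The $\Sigma$-part of a constituent of~(\ref{bad}) is thus a constituent of
$\big(s_{\nu,i}\otimes(\xi\circ\det)\big)\times\rho_\Sigma$. This representation
has no spherical vector, since $s_{\nu,i}$ has none. On the other hand,
$$
I_p=\chi_v|\cdot|^{1/2}\times\sigma_p\times\chi_v|\cdot|^{-1/2},
$$
and by (iii), the representation $(\sigma_p)_\Sigma$ is a product of unramified
unitary characters. So $(J_p)_\Sigma$ is the Langlands quotient of a standard
module induced from unramified characters, and it is spherical. Hence $J_p$ does
not occur in~(\ref{bad}).
\end{pf}

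\subsection{The local index}

Let $q\neq p$ be a split prime at which $U$ has level $\geq3$. A partition of
$P(\Q_q)\backslash G(\Q_q)/U_q$ into two sets gives a partition
$D=D_1\sqcup D_2$. By the proof of Lemma~\ref{galois}, it is Galois stable. It is
pulled back from the level $U^pU_p^0$, where the boundary is smooth, so the
closures $\cD_1$ and $\cD_2$ are disjoint. Let $\Delta_1$ and $\Delta_2$ be the
inverse images of $D_1$ and $D_2$ in $\ov W$.

\begin{prop}\label{finite}
If $\varphi$ is supported on $D_1$, then $Z=Z(\varphi)$ is the boundary of a class
in $H^{2k+1}(\ov W\setminus|Z|,\Delta_2)$ which is killed by $\NN$.
\end{prop}

\begin{pf}
By Proposition~\ref{special}, the class $\zz(\varphi)$ is the boundary of a class
in $H^{m+1}(\ov\XX\setminus\cD_1,\FF)$. This class may be chosen of Frobenius
weight $2k+2$. By proper base change and Deligne's bounds~\cite{De}, the group
$H^{m+1}(\cD_2,\FF)$ has weights $\leq m+1+d=2k+1$. So the class lifts to
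cohomology relative to $\cD_2$. Restrict it to the geometric generic fibre and
pass to $W$. This gives a class
$$
x_0\in H^{2k+1}(\ov W\setminus\Delta_1,\Delta_2)
$$
of weight $2k+2$, with $\NN x_0=0$. By Lemma~\ref{residue}, its boundary is the
class of $Z$ in $H^{2k+2}_{\Delta_1}(\ov W)$.

Compare the localization sequences for $|Z|$ and for $\Delta_1$. They show that
$x_0$ is the restriction of a class $x\in H^{2k+1}(\ov W\setminus|Z|,\Delta_2)$
with boundary $Z$, which again may be chosen of weight $2k+2$. Then $\NN x$ has
weight $2k$ and zero boundary, and it restricts to $\NN x_0=0$. So it comes from
$H^{2k+1}_{\Delta_1}(\ov W)$.

The closed strata of $\Delta_1$ are smooth projective toric bundles over abelian
varieties with potentially good reduction. Their cohomology is therefore pure for
Frobenius at $\pp$, and $H^{2k+1}_{\Delta_1}(\ov W)$ has weights $\geq2k+1$. Hence
$\NN x=0$.
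\end{pf}

\section{Cycles in analytic rank one}\label{Sec:end}
\setcounter{subsection}{1}
\setcounter{lemma}{0}

\begin{para}{Proof of Theorem~\ref{main}.}
The cycles are homologically trivial by Proposition~\ref{green}. They are
unramified by Proposition~\ref{finite}, applied with $D_2$ empty.

Let $\varphi$ and $\varphi'$ be separated, and let $\pp$ be a finite place. One of
the two separating primes is not below $\pp$. It defines a partition with
$\varphi$ supported on $D_1$ and $\varphi'$ supported on $D_2$. By
Proposition~\ref{finite}, the index at $\pp$ is zero.

Each infinite place of $F$ is given by an embedding $\tau$ over $K$. By
Lemma~\ref{galois} and Proposition~\ref{arch}, the index there is
$|\varepsilon_\tau|^2\,C_{E^\tau}(\varphi^\flat,\varphi')$. These coefficients all
have the same argument, so their sum is nonzero. Substituting~(\ref{flat}) gives
the formula. \hfill$\Box$
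\end{para}

\begin{cor}\label{nonzero}
Suppose $L(s,\Pi)$ has a simple zero at $s=\half$. Let $q_1$ and $q_2$ be distinct
split primes, and let $U$ be a level which is sufficiently small at both. Then the
homologically trivial cycles $Z(\varphi)$, $\varphi\in I^U$, span a subspace of
$\CH^{k+1}(\ov W)$ of dimension at least
$$
\prod_{p\neq q_1,q_2}\dim J_p^{U_p}.
$$
This number is positive for $U$ small enough.
\end{cor}

\begin{pf}
For $q=q_1,q_2$, fix a vector $\xi\neq0$ of $\sigma_q$, and let $w_0$ be the Weyl
element. Let $\varphi_q$ be supported on $Pw_0N_0$, with value $\xi$ on $w_0N_0$,
where $N_0\subset N(\Q_q)$ is a compact open subgroup. Then $(M_q\varphi_q)(1)$ is
a nonzero multiple of $\xi$. Let $\varphi_q'$ be supported on $PN_0^-$, with value
$\xi$ on $N_0^-$, where $N_0^-$ is a small open subgroup of the opposite unipotent
radical. The two supports are disjoint, and $(M_q\varphi_q,\varphi'_q)\neq0$.

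At every other prime, $(M_p\,\cdot\,,\,\cdot\,)$ induces a nondegenerate pairing
on $J_p^{U_p}$. Letting the components at these primes vary, Theorem~\ref{main}
gives a matrix of heights of the stated rank. This proves the bound.

For non-split $p$, the quotient $J_p$ is spherical by (ii). Indeed, the factors in
the formula for $M_p$ on the spherical vector (Casselman~\cite{Cas}) do not vanish
in the range of convergence. So the product is positive once $U$ is small at the
split primes where $\sigma$ ramifies.
\end{pf}

\begin{example}
The root number of $\Pi$ is $(-1)^b$, so the central value vanishes whenever $b$
is odd. Let $\pi_0$ be the symmetric cube of a newform without complex
multiplication, of even weight $k_0\geq4$ and trivial character. Suppose all
primes of its level split in $K$. Twist the base change of $\pi_0$ by a Hecke
character which is trivial on $\A_\Q^\times$, ramified only at split primes,
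sufficiently ramified at the primes of the level, and of type
$(\lambda/\ov\lambda)^\delta$ with
$$
k_0+2\leq2\delta\leq3k_0-6 .
$$
The weights of the twist avoid $\pm\half$, and exactly one of them is negative.
The endoscopic classification~\cite{KMSW} provides a representation $\sigma$
giving this $\Pi$, and the height formula applies to it. (The classification is
used only in this example.)
\end{example}

\end{document}
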